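\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,esint}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Polyharmonic equations with supercritical absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation
$$
(-\Delta)^m u+|u|^{p-1}u=f \quad\mbox{ in }\Omega\subset\R^N,
$$
where $p>1$ and $u$ takes values in $\R^n$. We show that for every $m\geq 3$, in contrast to $m\leq 2$, finite energy solutions with smooth data can be unbounded, and non-trivial entire solutions with $f=0$ can exist. For $n\geq 2$, each of these phenomena occurs if and only if $p\geq p_c$, where $p_c=p_c(N,m)$ is determined by an elementary equation and exceeds the Sobolev exponent. For scalar solutions we locate the threshold up to $O(N^{-3})$, and for large $m$ we prove that regularity holds for all $p$ if and only if $N\leq 2m+4$.
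\end{abstract}

\section{Introduction and the main results}

The subject of this paper is the equation
\begin{equation}\label{eq}
(-\Delta)^m u+g(u)=f\quad\mbox{ in }\Omega,\qquad g(u)=|u|^{p-1}u,
\end{equation}
together with its homogeneous version
\begin{equation}\label{eq0}
(-\Delta)^m u+g(u)=0\quad\mbox{ in }\R^N.
\end{equation}
Here $N,m,n\geq 1$ are integers, $p>1$, $\Omega\subset\R^N$ is open and $u:\Omega\to\R^n$. Thus $n=1$ corresponds to real solutions of arbitrary sign and $n=2$ to complex solutions.

A \emph{weak solution} is a function $u\in H^m_{loc}\cap L^{p+1}_{loc}$ which satisfies the equation in the sense of distributions. If $\Omega$ and $f$ are bounded, the Dirichlet problem
\begin{equation}\label{dir}
(-\Delta)^m u+g(u)=f,\qquad u\in H^m_0(\Omega)\cap L^{p+1}(\Omega),
\end{equation}
has exactly one solution, namely the minimizer of the strictly convex functional
$$
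\int_\Omega \Big(\frac12|D^mu|^2+\frac{|u|^{p+1}}{p+1}-f\cdot u\Big)dx .
$$
We address two questions whose answers for $m=1$ come from the maximum principle.

The first is whether weak solutions with smooth data are classical. For equations of arbitrary order with $g(u)\cdot u\geq 0$, this was proved by von Wahl \cite{vW} and Luckhaus \cite{Lu} under growth restrictions which reach the Sobolev exponent $p_S=(N+2m)/(N-2m)$. Tomi \cite{To} showed that no restriction is needed if $m=2$ and $g$ is monotone. Grunau and Sweers \cite{GS} relaxed the growth condition on one side only, which does not cover odd supercritical powers; see also \cite{GGS}.

The second question is whether \eqref{eq0} has only the zero solution when nothing is assumed at infinity. For $m=1$ this goes back to Keller and Osserman, see Brezis \cite{Br}. Bernis \cite{Be} treated all $m$ in the subcritical range, and D'Ambrosio and Mitidieri \cite{DM} obtained Liouville theorems for $m=2$ beyond that range. Non-negative solutions vanish for all $m$ and $p>1$ by Ng\^o, Nguyen, Phan and Ye \cite{NNPY}. Ghergu, Miyamoto and Moroz \cite[Theorem 1.1]{GMM} proved a corresponding result for inequalities with nonlocal absorption.

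As far as we know, both questions have remained open for $m\geq 3$ and $p>p_S$. The answers involve a new exponent. Throughout the paper we write
$$
a=\frac{2m}{p-1},\qquad s=N-2m,\qquad \alpha_j=a+2j,\qquad \beta_j=s-a+2j .
$$
If $N>2m$, then $p\geq p_S$ means $0<a\leq s/2$. For such $a$ let
\begin{equation}\label{theta}
\theta(\xi)=\sum_{j=0}^{m-1}\Big(\arctan\frac{\xi}{\alpha_j}-\arctan\frac{\xi}{\beta_j}\Big),\qquad \Theta(a)=\max_{\xi\geq 0}\theta(\xi).
\end{equation}
The function $\Theta$ is continuous and strictly decreasing, and $\Theta(s/2)=0$. If $\Theta(0+)>\pi$, we define
$$
p_c=p_c(N,m)=1+\frac{2m}{a_c},\qquad\mbox{ where }\ \Theta(a_c)=\pi ,
$$
so that $p_c>p_S$. In all other cases, including $N\leq 2m$, we put $p_c=\infty$. Lemma \ref{lpc} shows that $p_c=\infty$ if $m\leq 2$ or $N\leq 2m+4$, and gives a closed formula for $m=3$. It also shows that for fixed $m\geq 3$
\begin{equation}\label{asym}
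p_c=1+\frac{4m}{\big(1-\sin\frac{\pi}{m}\big)N}+O(N^{-2})\quad\mbox{ as }N\to\infty .
\end{equation}

Below $p_c$ both answers are positive.

\begin{theorem}\label{th1}
Assume $N,m,n\geq 1$ and $1<p<p_c$.
\begin{enumerate}
\item[\rm (i)] If $f\in L^\infty(\Omega)$, then every weak solution of \eqref{eq} is continuous and
$$
|u(x)|\leq C\Big({\rm dist}(x,\partial\Omega)^{-\frac{2m}{p-1}}+\|f\|_\infty^{1/p}\Big)\quad\mbox{ in }\Omega,
$$
where $C=C(N,m,n,p)$.
\item[\rm (ii)] The only weak solution of \eqref{eq0} is $u\equiv 0$.
\end{enumerate}
\end{theorem}

By linear theory, $u\in C^{2m}(\Omega)$ in (i) whenever $f$ is H\"older continuous. For complex solutions and for systems, the range of $p$ is exact.

\begin{theorem}\label{th2}
Assume $n\geq 2$ and $p_c\leq p<\infty$.
\begin{enumerate}
\item[\rm (i)] For every bounded domain $\Omega$ there is $f\in C_c^\infty(\Omega)$ such that the solution of \eqref{dir} is unbounded near an interior point.
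\item[\rm (ii)] Equation \eqref{eq0} has a radial solution $U\in C^{2m}(\R^N)$, $U\not\equiv 0$, with $|U(x)|\leq C(1+|x|)^{-a}$.
\end{enumerate}
\end{theorem}

The scalar equation has counterexamples as well.

\begin{theorem}\label{th3}
Assume $n=1$ and $m\geq 3$. There are constants $N_m$, $C_m$ depending only on $m$, and an absolute constant $m_0$, such that both conclusions of Theorem \ref{th2} hold in each of the following cases:
\begin{enumerate}
\item[\rm (a)] $\displaystyle N-2m-\frac{4m}{p-1}\geq (N+2m-4)\sin\frac{5\pi}{4m}$;
\item[\rm (b)] $N\geq N_m$ and $p\geq p_c+C_mN^{-3}$;
\item[\rm (c)] $m\geq m_0$, $N\geq 2m+5$ and $p\geq 8m+1$.
\end{enumerate}
The solution $U$ changes sign outside every ball.
\end{theorem}

Given any $m\geq3$ and $p>1$, condition (a) holds for all large $N$. For instance, it applies to $-\Delta^3u+u^3=f$ when $N\geq 409$. Some correction term in (b) is necessary:

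\begin{theorem}\label{th4}
Assume $n=1$ and $p_c<\infty$. Then there is $\varepsilon>0$ such that the conclusions of Theorem \ref{th1} hold for all $1<p<p_c+\varepsilon$.
\end{theorem}

Theorems \ref{th1}--\ref{th3} and Lemma \ref{lpc} combine to give the following statement.

\begin{corollary}
Let {\rm (P)} be either of the properties {\rm (i)}, {\rm (ii)} in Theorem \ref{th1}.
\begin{enumerate}
\item[\rm (i)] For $n\geq 1$, {\rm (P)} holds for all $N$ and all $p>1$ if and only if $m\leq 2$.
\item[\rm (ii)] For $n\geq 1$ and $m\geq m_0$, {\rm (P)} holds for all $p>1$ if and only if $N\leq 2m+4$.
\item[\rm (iii)] For $n\geq 2$ and $m=3$, {\rm (P)} holds for all $p>1$ if and only if $N\leq 30$.
\end{enumerate}
\end{corollary}

We do not determine the exact set of exponents for $n=1$, and we do not discuss regularity up to the boundary.

In \cite{GMM}, rescaled powers of a cut-off function yield a universal integral estimate without any knowledge of the signs of $\Delta^ju$. Integral information of this kind is then fed into a linear result for $(-\Delta)^m$, such as the representation formula of \cite{CDM}. Lemma \ref{lint} is a similar estimate for solutions without a sign, in energy form as in \cite{Be}, and Lemma \ref{lrep}, used for the sign changes in Theorem \ref{th3}, carries the representation step over to such solutions. Positivity of the Riesz kernel is then no longer enough. What decides the problem is the argument of its Mellin transform, which is $\theta$ up to sign.

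If $\Theta(a)<\pi$, we combine the integral estimate with a multiplier of the type introduced by Popov \cite{Po} in control theory. This is related to the monotonicity formulae for the equation with the opposite sign \cite{DDWW,Bl,LWZ}; for $m=3$ the dimension $30$ already appears in \cite{LWZ}. The passage from a Liouville theorem to pointwise bounds follows \cite{PQS}. If $\Theta(a)\geq\pi$, there is an explicit spiralling complex solution; compare the linear example of Frehse \cite{Fr}. Real solutions are obtained by a rigorous harmonic balance in the spirit of Bergen and Franks \cite{BF}, with estimates that are uniform in $p$. Unbounded solutions of the linear polyharmonic Dirichlet problem were recently found by Li \cite{Li}. Those singularities are caused by an irregular boundary, whereas ours are interior.

\section{Preliminaries}

We use the following standard facts. If $u$ and $\Delta^mu$ are bounded in a ball, then $u$ is bounded in $C^1$ on smaller balls. Locally bounded solutions of \eqref{eq0} belong to $C^{2m}$. Equation \eqref{eq0} is invariant under the scaling $u\mapsto R^au(R\,\cdot)$, and $ap=a+2m$.

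\begin{lemma}\label{lint}
Let $u$ be a weak solution of \eqref{eq0}. Then, for all concentric balls $B_R\subset B_{2R}$,
\begin{equation}\label{int}
\sum_{k=0}^mR^{2k-2m}\int_{B_R}|D^ku|^2+\int_{B_R}|u|^{p+1}\leq \frac{C}{R^{2m}}\int_{B_{2R}}|u|^2\leq C'R^{s-2a},
\end{equation}
with constants independent of $u$ and of the ball. In particular, $u\equiv0$ if $s<2a$.
\end{lemma}

\begin{proof}
By scaling we take $R=1$. Let $\psi\in C_c^\infty(B_2)$ satisfy $0\leq\psi\leq1$ and $\psi=1$ on $B_1$. Fix an integer $\kappa$ with $(\kappa-m)(p+1)\geq 2\kappa$ and put
$$
I_k=\int|D^ku|^2\psi^{2(\kappa-m+k)},\qquad J=\int|u|^{p+1}\psi^{2\kappa}.
$$
Testing the equation with $u\psi^{2\kappa}$ gives $I_m+J\leq CI_m^{1/2}\sum_{k<m}I_k^{1/2}$. For $1\leq k<m$, an integration by parts gives $I_k\leq CI_{k-1}^{1/2}(I_{k+1}^{1/2}+I_k^{1/2})$. By induction, $I_k\leq\epsilon I_{k+1}+C_\epsilon I_0$ for every $\epsilon>0$. Hence
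$$
\sum_{k=0}^mI_k+J\leq CI_0\leq C'J^{\frac2{p+1}},
$$
where the last step is H\"older's inequality. This proves the first inequality in \eqref{int}. It also bounds $J$ and $\int_{B_1}|u|^2$ by a universal constant, and the second inequality follows by scaling.
\end{proof}

The next result is a signed counterpart of \cite[Lemma 2.4]{GMM}.

\begin{lemma}\label{lrep}
Let $N>2m$ and let $\Gamma(x)=c|x|^{-s}$ be the fundamental solution of $(-\Delta)^m$. Every bounded solution of \eqref{eq0} satisfies $u=-\Gamma*g(u)$. If $n=1$ and $u\not\equiv0$, then $u$ changes sign outside every ball.
\end{lemma}

\begin{proof}
By \eqref{int} and H\"older's inequality, $\fint_{B_R}|u|\leq CR^{-a}$ and $\int_{B_R}|u|^p\leq CR^{s-a}$. Summing over dyadic annuli we obtain
$$
\fint_{B_R}\Gamma*|u|^p\leq CR^{-s}\int_{B_{2R}}|u|^p+C\int_{|y|>2R}|y|^{-s}|u|^p\,dy\leq CR^{-a}.
$$
Thus $h=u+\Gamma*g(u)$ is polyharmonic and $\fint_{B_R}|h|\to0$ as $R\to\infty$. Interior estimates give $h\equiv0$.

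Suppose $n=1$ and, say, $u\geq0$ outside a ball. The representation gives $0\leq u\leq C|x|^{-s}$ for large $|x|$. Hence $R^{-2m}\int_{B_{2R}}u^2\to0$, and $u\equiv0$ by \eqref{int}.
\end{proof}

Let now $0<a\leq s/2$ and write
\begin{equation}\label{cyl}
u(x)=|x|^{-a}w(t,\omega),\qquad t=-\log|x|,\quad \omega=x/|x| .
\end{equation}
Away from the origin, \eqref{eq0} is equivalent to
\begin{equation}\label{eqw}
\cL w+g(w)=0\quad\mbox{ on }\R\times S^{N-1},
\end{equation}
where
$$
\cL=\prod_{j=0}^{m-1}\Big[(a+2j+\partial_t)(N-2-2j-a-\partial_t)-\Delta_{S^{N-1}}\Big].
$$
On spherical harmonics of degree $\ell$ the operator $\cL$ acts as $P_\ell(\partial_t)$, with
$$
P_\ell(\zeta)=\prod_{j=0}^{m-1}(\ell+\alpha_j+\zeta)(\ell+\beta_j-\zeta).
$$
For real $\xi$ we have
\begin{equation}\label{symb}
P_\ell(i\xi)=\prod_{j=0}^{m-1}\Big[(\ell+\alpha_j)(\ell+\beta_j)+\xi^2+i(s-2a)\xi\Big]=|P_\ell(i\xi)|\,e^{i\theta_\ell(\xi)},
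\end{equation}
where
\begin{equation}\label{thl}
\theta_\ell(\xi)=\sum_{j=0}^{m-1}\arctan\frac{(s-2a)\xi}{(\ell+\alpha_j)(\ell+\beta_j)+\xi^2}.
\end{equation}
In particular $\theta_0=\theta$, and $0\leq\theta_\ell\leq\theta$ on $[0,\infty)$.

Let $a<s/2$, $\ell=0$ and $\xi>0$. The terms in \eqref{thl} decrease with $j$. The $j$-th term increases up to $\xi=\sqrt{\alpha_j\beta_j}$, where it equals $\arcsin\frac{s-2a}{s+4j}$, and then decreases to zero. Setting $\bar\xi=\sqrt{\alpha_{m-1}\beta_{m-1}}$, we conclude that every maximum point of $\theta$ lies in $[\sqrt{\alpha_0\beta_0},\bar\xi\,]$ and that
\begin{equation}\label{two}
m\arcsin\frac{s-2a}{s+4m-4}\leq\theta(\bar\xi)\leq\Theta(a)\leq m\arcsin\frac{s-2a}{s}.
\end{equation}

\begin{lemma}\label{lpc}
\begin{enumerate}
\item[\rm (i)] If $m\leq2$ or $N\leq2m+4$, then $p_c=\infty$.
\item[\rm (ii)] If $m\geq3$, then \eqref{asym} holds.
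\item[\rm (iii)] If $m=3$, then $p_c<\infty$ if and only if $N\geq31$. In that case
$$
p_c=1+\frac{6}{b-2-d},\qquad b=\frac{N-2}2,\quad d=\Big(\frac{3b^2+8+3b\sqrt{b^2-16}}{8}\Big)^{1/2}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Each term in \eqref{theta} is less than $\pi/2$, which settles $m\leq2$. If $s\leq4$, then $\beta_j\leq\alpha_{j+2}$. The resulting upper bound telescopes, and $\theta(\xi)\leq\arctan(\xi/\alpha_0)+\arctan(\xi/\alpha_1)<\pi$.

(ii) By \eqref{two}, $a_c$ exists for large $N$ and $s\sin\frac\pi m\leq s-2a_c\leq(s+4m-4)\sin\frac\pi m$.

(iii) Let $N\geq7$, $d=s/2-a$ and $X=\xi^2+b^2+\frac83-d^2$. Expanding \eqref{symb} gives $\im P_0(i\xi)=2d\xi H$, where
$$
H=3X^2-4d^2\xi^2-16b^2-\tfrac{16}3 .
$$
Since $0<\theta<3\pi/2$ for $\xi>0$ and $d>0$, the sign of $H$ is that of $\pi-\theta(\xi)$. At $a=0$,
$$
H=3\xi^4-(N^2-24N+68)\xi^2+8(N-2)(N-4).
$$
This takes negative values exactly when $N^2-24N+68>\sqrt{96(N-2)(N-4)}$, that is, when $N\geq31$. At $a=a_c$, the function $H$ is a quadratic in $\xi^2$ with a positive double root. At this root $X=2d^2/3$, which yields
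$$
4d^4-(3b^2+8)d^2+12b^2+4=0\quad\mbox{ and }\quad 5d^2>3b^2+8 .
$$
The inequality selects the larger root $d^2$.
\end{proof}

Finally we record a degree argument, which will be applied in two settings:
\begin{itemize}
\item $\mathcal X=C(\mathbb T;\R^n)$ for a flat torus $\mathbb T$, and $A=(-\Delta)^m+V$ with $V$ smooth, $0\leq V\leq1$, $V\not\equiv0$;
\item $\mathcal X$ is the space of radial functions in $C(\overline B_1;\R^n)$, and $A=(-\Delta)^m$ with Dirichlet conditions.
\end{itemize}
In both cases $A$ is coercive, and $A^{-1}:\mathcal X\to\mathcal X$ is compact by $L^q$ estimates.

\begin{lemma}\label{ldeg}
Let $F\in\mathcal X$. If the solutions $v\in\mathcal X$ of $Av+g(v)=\tau F$, $0\leq\tau\leq1$, form a bounded set, then there is a solution in $\mathcal X$ for $\tau=1$.
\end{lemma}

\begin{proof}
Testing with $v$ shows that $Av+\tau g(v)=0$ has only the zero solution for $\tau\geq0$. So $v\mapsto v+A^{-1}g(v)$ has Leray--Schauder degree one on every ball about the origin. On a large ball, this map is admissibly homotopic to $v\mapsto v+A^{-1}(g(v)-F)$.
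\end{proof}

\section{Proof of Theorem \ref{th1}}

We begin by reducing the theorem to a statement about bounded solutions.

\begin{proposition}\label{pred}
If \eqref{eq0} has no bounded solution other than zero, then both conclusions of Theorem \ref{th1} hold.
\end{proposition}

\begin{proof}
{\bf Step 1:} Every weak solution $u\in C(\overline B_1)$ of \eqref{eq} in $B_1$ satisfies
\begin{equation}\label{ko}
|u(0)|\leq C\big(1+\|f\|_{L^\infty(B_1)}^{1/p}\big).
\end{equation}

Otherwise there are $u_k,f_k$ with $|u_k(0)|\geq k(1+\|f_k\|_\infty^{1/p})$. Let $x_k$ maximize $(1-|x|)^a|u_k(x)|$, and put $d_k=1-|x_k|$, $M_k=|u_k(x_k)|$. Then $M_k\geq d_k^aM_k\geq|u_k(0)|$, and $|u_k|\leq2^aM_k$ in $B_{d_k/2}(x_k)$. The functions $M_k^{-1}u_k(x_k+M_k^{-1/a}y)$ are therefore bounded by $2^a$ for $|y|<k^{1/a}/2$ and have modulus one at $y=0$. They solve \eqref{eq} with right-hand sides bounded by $k^{-p}$. A subsequence converges to a non-trivial bounded solution of \eqref{eq0}, which is impossible.

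\medskip
\noindent{\bf Step 2:} If $u$ is any weak solution in $B_3$ and $f\in L^\infty(B_3)$, then $|u|\leq C(1+\|f\|_\infty^{1/p})$ a.e.\ in $B_{1/2}$.

Take $\eta\in C_c^\infty(B_3)$ with $\eta=1$ on $B_2$, and regard $v=\eta u$ as a function on $\mathbb T=\R^N/(8\mathbb Z)^N$. Choose the potential $V$ so that it vanishes on $B_3$. Then
$$
F:=Av+g(v)\in H^{-m}(\mathbb T)+L^{\frac{p+1}p}(\mathbb T),\qquad F=f\ \mbox{ in }B_2 .
$$
The mollifications $F_\epsilon$ converge to $F$ in this space, and $|F_\epsilon|\leq\|f\|_\infty$ in $B_{3/2}$ for small $\epsilon$.

By Step 1, every continuous solution of $Az+g(z)=\tau F_\epsilon$ with $0\leq\tau\leq1$ obeys
$$
\|z\|_\infty\leq C+C\big(\|F_\epsilon\|_\infty+\|z\|_\infty\big)^{1/p}.
$$
Since $p>1$, Lemma \ref{ldeg} provides a continuous solution $v_\epsilon$ for $\tau=1$. Applying Step 1 once more, we get $|v_\epsilon|\leq C(1+\|f\|_\infty^{1/p})$ in $B_{1/2}$.

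We subtract the equations for $v_\epsilon$ and $v$ and test with $v_\epsilon-v$. As $(g(y)-g(z))\cdot(y-z)\geq c|y-z|^{p+1}$, we find
$$
\|v_\epsilon-v\|_{H^m}^2+\|v_\epsilon-v\|_{p+1}^{p+1}\leq o(1)\big(\|v_\epsilon-v\|_{H^m}+\|v_\epsilon-v\|_{p+1}\big).
$$
Hence $v_\epsilon\to v$, and Step 2 follows.

By Step 2 and scaling, weak solutions are locally bounded, thus continuous, and satisfy the estimate in (i). Part (ii) follows by applying (i) in arbitrarily large balls.
\end{proof}

Assume $0<a\leq s/2$. Let $u$ be a bounded solution of \eqref{eq0} and define $w$ by \eqref{cyl}. For $k\in\mathbb Z$ put
$$
Z_k=(k,k+1)\times S^{N-1},\qquad E_k=\|w\|_{H^m(Z_k)}^2+\int_{Z_k}|w|^{p+1}.
$$
Lemma \ref{lint}, applied in the ball of radius $e^{-k}$ about the origin, gives
\begin{equation}\label{Ek}
\sup_{k\in\mathbb Z}E_k<\infty .
\end{equation}

Let $Y$ run through a real orthonormal basis of spherical harmonics, let $\ell$ denote the degree of $Y$, and write $v_Y(t)=\int v(t,\omega)Y(\omega)\,d\omega$. For $v\in C_c^{2m}(\R\times S^{N-1})$, Plancherel's theorem gives
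\begin{equation}\label{Q}
\begin{aligned}
Q_0(v)&:=\int\cL v\cdot v=\sum_Y\int_\R\re P_\ell(i\xi)\,|\widehat{v_Y}|^2d\xi,\\
Q_1(v)&:=\int\cL v\cdot \partial_tv=\sum_Y\int_\R\xi\im P_\ell(i\xi)\,|\widehat{v_Y}|^2d\xi .
\end{aligned}
\end{equation}
For an integer $T\geq1$, let $\chi=\chi_T(t)$ be a smooth cut-off function supported in $(-T,T+1)$ and equal to one near $[-T+1,T]$, with derivatives bounded independently of $T$.

\begin{lemma}\label{lloc}
With $C$ independent of $T$,
$$
\Big|Q_0(\chi w)+\int\chi^2|w|^{p+1}\Big|+|Q_1(\chi w)|\leq C(E_T+E_{-T}).
$$
\end{lemma}

\begin{proof}
From \eqref{eqw} and $g(w)\cdot\partial_tw=\partial_t|w|^{p+1}/(p+1)$ we obtain
\begin{align*}
Q_0(\chi w)+\int\chi^2|w|^{p+1}&=\int[\cL,\chi]w\cdot\chi w,\\
Q_1(\chi w)&=\int[\cL,\chi]w\cdot\partial_t(\chi w)-\frac{p-1}{p+1}\int\chi\chi'|w|^{p+1}.
\end{align*}
The commutator $[\cL,\chi]$ has order at most $2m-1$, and its coefficients are compactly supported in $Z_T\cup Z_{-T}$. So each commutator integral contains at most $2m$ derivatives of $w$ in total. After integration by parts, at most $m$ of them fall on each factor, and the Cauchy--Schwarz inequality gives the claim.
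\end{proof}

\noindent{\bf Proof of Theorem \ref{th1} completed.}
By Proposition \ref{pred} it suffices to show that a bounded solution $u$ of \eqref{eq0} vanishes. By Lemma \ref{lint} we may assume $0<a\leq s/2$. Then $p<p_c$ means $\Theta(a)<\pi$. We claim that for some $K>0$
\begin{equation}\label{popov}
\cos\theta_\ell(\xi)+K\xi\sin\theta_\ell(\xi)\geq\frac12\quad\mbox{ for all }\ell\geq0,\ \xi\in\R .
\end{equation}
By symmetry let $\xi\geq0$. If $\theta_\ell(\xi)\leq\pi/3$, any $K>0$ will do. Otherwise $\pi/3<\theta_\ell(\xi)\leq\min\{\Theta(a),m\xi/a\}$, so that
$$
\xi\sin\theta_\ell(\xi)\geq\frac{\pi a}{3m}\min\Big\{\sin\frac\pi3,\ \sin\Theta(a)\Big\}>0,
$$
and \eqref{popov} holds for large $K$.

Since $|P_\ell(i\xi)|\geq((\ell+a)^2+\xi^2)^m$, it follows from \eqref{Q} and \eqref{popov} that $Q_0(v)+KQ_1(v)\geq c\|v\|_{H^m}^2$. Taking $v=\chi w$ and using Lemma \ref{lloc}, we arrive at
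\begin{equation}\label{sum}
\sum_{|k|<T}E_k\leq C(E_T+E_{-T}).
\end{equation}
By \eqref{Ek}, the series $\sum E_k$ converges. Then the right-hand side of \eqref{sum} tends to zero as $T\to\infty$, and so $w\equiv0$. \qed

\section{Proof of Theorem \ref{th2}}

Both Theorem \ref{th2} and Theorem \ref{th3} rest on the next proposition.

\begin{proposition}\label{pper}
Let $n\geq1$ and $0<a<s/2$. Suppose that
\begin{equation}\label{ode}
P_0(\partial_t)w+g(w)=0
\end{equation}
has a periodic solution $w\in C^{2m}(\R;\R^n)$, $w\not\equiv0$. Then both conclusions of Theorem \ref{th2} hold.
\end{proposition}

\begin{proof}
(i) The function $u(x)=|x|^{-a}w(-\log|x|)$ is unbounded near the origin and solves \eqref{eq0} away from it. It satisfies $|D^ku|\leq C|x|^{-a-k}$ for $k\leq2m$. Since $a(p+1)=2a+2m<N$, we have $u\in H^m_{loc}\cap L^{p+1}_{loc}\cap W^{2m,1}_{loc}(\R^N)$, and $u$ is a weak solution in all of $\R^N$.

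Choose $0<r_1<r_2<1$ such that $u\neq0$ for $r_1\leq|x|\leq r_2$. Then $u$ is smooth near this annulus. Let $\eta\geq 0$ be a smooth radial function with $\eta=1$ on $B_{r_1}$, $\eta=0$ outside $B_{r_2}$, and $\eta^p\in C^\infty$. The usual cut-off built from $e^{-1/r}$ has these properties. Then $\eta u$ solves \eqref{dir} in $B_1$ with the radial datum
$$
f=[(-\Delta)^m,\eta]u+(\eta^p-\eta)g(u)\in C_c^\infty(B_1).
$$
As $\eta u$ has compact support, scaling and translation place this example in any domain.

(ii) We keep the same $f$. By uniqueness, \eqref{dir} has no bounded solution in $B_1$. Lemma \ref{ldeg} therefore yields $\tau_k\in[0,1]$ and radial solutions $u_k\in C(\overline B_1)$ of \eqref{dir} with data $\tau_kf$, such that
$$
M_k=\|u_k\|_\infty=|u_k(x_k)|\to\infty .
$$
Testing with $u_k$ shows that $(u_k)$ is bounded in $H_0^m(B_1)$. By radial symmetry it is uniformly bounded for $|x|\geq1/2$, so $|x_k|<1/2$ for large $k$.

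Put $U_k(y)=M_k^{-1}u_k(M_k^{-1/a}y)$ and $y_k=M_k^{1/a}|x_k|e_1$. Then $|U_k|\leq1=|U_k(y_k)|$, and $U_k$ solves \eqref{eq} with right-hand side tending to zero uniformly. Suppose $|y_k|\to\infty$ along a subsequence. Then a further subsequence of $U_k(y_k+\cdot)$ converges locally uniformly to a non-trivial bounded solution of \eqref{eq0} which depends on the first coordinate only. This contradicts Lemma \ref{lint} in dimension one.

Hence $(y_k)$ is bounded, and a subsequence of $U_k$ converges to a bounded radial solution $U\not\equiv0$ of \eqref{eq0}. By \eqref{int}, the radial functions $R^aU(R\,\cdot)$, $R>0$, are bounded in $H^1(B_2)$. They are thus bounded on the unit sphere, which means that $|U(x)|\leq C|x|^{-a}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th2} completed.}
If $p\geq p_c$, then $a<s/2$ and $\Theta(a)\geq\pi$. So $\theta(\xi)=\pi$ for some $\xi>0$, and $P_0(i\xi)<0$ by \eqref{symb}. Identifying $\mathbb C$ with a plane in $\R^n$, we see that
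$$
w(t)=|P_0(i\xi)|^{\frac1{p-1}}e^{i\xi t}
$$
solves \eqref{ode}. Proposition \ref{pper} applies. \qed

\section{Proof of Theorem \ref{th3}}

We need a real periodic solution of \eqref{ode}. Its higher harmonics will be controlled by the increasing function
$$
\sigma(\xi)=\xi\frac{d}{d\xi}\log|P_0(i\xi)|=\sum_{j=0}^{m-1}\Big(\frac{\xi^2}{\alpha_j^2+\xi^2}+\frac{\xi^2}{\beta_j^2+\xi^2}\Big),\qquad\xi>0 .
$$

\begin{proposition}\label{preal}
Let $0<a<s/2$, and let $\xi_0>0$ satisfy $\sigma_0:=\sigma(\xi_0)\geq3$. Assume that either
\begin{equation}\label{h1}
\theta(\xi_0)\geq\pi+\frac\pi4\,3^{3-\sigma_0},
\end{equation}
or
\begin{equation}\label{h2}
p\leq\frac32\quad\mbox{ and }\quad\theta(\xi_0)\geq\pi+(p-1)^2 .
\end{equation}
Then \eqref{ode} has a real periodic solution $w\in C^{2m}(\R)$, $w\not\equiv0$.
\end{proposition}

\begin{proof}
Fix $\xi_1>\xi_0$ with $\theta(\xi_1)<\pi/2$. For $\xi\in[\xi_0,\xi_1]$ and $k\in\mathbb Z$ put $\mu_k=P_0(ik\xi)$. Since $\sigma$ is increasing,
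\begin{equation}\label{mu}
|\mu_k|\geq|k|^{\sigma_0}|\mu_1|\quad\mbox{ for }k\neq0 .
\end{equation}
Let $\Lambda=\{3,5,7,\dots\}$. Consider the Banach space of real continuous $2\pi$-periodic functions $v$ whose Fourier coefficients $v_k=\fint v(\tau)e^{-ik\tau}d\tau$ vanish unless $|k|\in\Lambda$. Let $\mathcal B$ be the ball $\|v\|_\infty\leq1/10$ in this space. For $v\in\mathcal B$ we write
$$
W(\tau)=\cos\tau+v(\tau),\qquad g_k=\fint g(W)e^{-ik\tau}d\tau .
$$
As $W(\tau+\pi)=-W(\tau)$, we have $g_k=0$ for even $k$.

\medskip
\noindent{\bf Step 1:} We have $\re g_1>0$ and $|g_k|\leq\frac53|g_1|$ for all $k$.

With respect to the normalized measure, $\|W\|_{p+1}\geq\|W\|_p$ and $\|W\|_{p+1}\geq\|W\|_2\geq1/\sqrt2$. Therefore
$$
\re g_1=\fint g(W)(W-v)\geq\Big(\frac1{\sqrt2}-\frac1{10}\Big)\fint|W|^p\geq\frac35\fint|W|^p\geq\frac35|g_k| .
$$
In particular, $\phi(v)=\arg g_1\in(-\pi/2,\pi/2)$ is a continuous function on $\mathcal B$.

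\medskip
\noindent{\bf Step 2:} The equations for the higher harmonics.

Define
$$
\mathcal T(\xi,v)=-\frac{|\mu_1|}{2|g_1|}\sum_{|k|\in\Lambda}\frac{g_k}{\mu_k}e^{ik\tau}.
$$
This function is real. By Step 1 and \eqref{mu},
$$
\|\mathcal T(\xi,v)\|_\infty\leq\frac53\sum_{k\in\Lambda}k^{-3}<\frac53\cdot0.052<\frac1{10},\qquad
\|\partial_\tau\mathcal T(\xi,v)\|_\infty\leq\frac53\sum_{k\in\Lambda}k^{-2}.
$$
So $\mathcal T$ is a continuous compact map from $[\xi_0,\xi_1]\times\mathcal B$ into the interior of $\mathcal B$. For such a map, the Leray--Schauder continuation theorem \cite{LS} gives a connected set $\mathcal C$ of pairs $(\xi,v)$ with $v=\mathcal T(\xi,v)$ which meets both $\{\xi=\xi_0\}$ and $\{\xi=\xi_1\}$.

\medskip
\noindent{\bf Step 3:} On $\mathcal C$ we have $|\phi|<\frac\pi43^{3-\sigma_0}$. If $p\leq3/2$, we also have $|\phi|<(p-1)^2$.

For $(\xi,v)\in\mathcal C$ the function $W$ is $C^1$, and $\fint g(W)W'=0$. Hence $-\im g_1=\fint g(W)v'$. Inserting the series for $v$ and using \eqref{mu}, we obtain
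\begin{equation}\label{phase}
|\sin\phi|\leq\sum_{k\in\Lambda}k^{1-\sigma_0}\frac{|g_k|^2}{|g_1|^2}.
\end{equation}
By Step 1, the right-hand side is at most
$$
\frac{25}9\Big(\frac{\pi^2}8-1\Big)3^{3-\sigma_0}<\frac{3^{3-\sigma_0}}{\sqrt2}.
$$
The first bound follows from the convexity of $\arcsin$ on $[0,1]$.

Let now $p\leq3/2$ and $h=g(W)-W$. We have $|g(y)-y|\leq(p-1)|y|\log(1/|y|)$ for $|y|\leq1$, and $|g(y)-y|\leq(p-1)|y|(|y|-1)$ for $|y|\geq1$. Since $|W|\leq11/10$, this gives $|h|\leq\frac25(p-1)$. Hence $|g_1|\geq\frac12-\frac15=\frac3{10}$. For $k\in\Lambda$ we have $g_k=v_k+h_k$ and $|v_k|\leq|g_k|/(54|g_1|)\leq|g_k|/2$, so $|g_k|\leq2|h_k|$. Bessel's inequality gives $\sum_{k\in\Lambda}|h_k|^2\leq\frac2{25}(p-1)^2$. From \eqref{phase} we now get
$$
|\sin\phi|\leq\frac19\cdot\frac{100}9\cdot\frac8{25}(p-1)^2<\frac25(p-1)^2 ,
$$
and the second bound follows since $|\phi|\leq\frac\pi2|\sin\phi|$.

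\medskip
\noindent{\bf Step 4:} The equation for the first harmonic.

Consider the continuous function $\theta(\xi)-\pi-\phi(v)$ on $\mathcal C$. It is positive where $\xi=\xi_0$, by Step 3 and \eqref{h1} or \eqref{h2}. It is negative where $\xi=\xi_1$. So it vanishes at some $(\xi,v)\in\mathcal C$, and there $\mu_1/|\mu_1|=-g_1/|g_1|$.

Put $\lambda=|\mu_1|/(2|g_1|)$. Since $W_{\pm1}=1/2$, the last identity says that $\mu_kW_k+\lambda g_k=0$ for $k=\pm1$. The same relation holds for $|k|\in\Lambda$ because $v=\mathcal T(\xi,v)$, and it is trivial for even $k$. Thus $w(t)=\lambda^{1/(p-1)}W(\xi t)$ solves \eqref{ode} in the sense of distributions. As $g(w)$ is continuous, $w\in C^{2m}(\R)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th3} completed.}
In view of Proposition \ref{pper} and Lemma \ref{lrep}, it remains to verify the hypotheses of Proposition \ref{preal}. In all three cases $a<s/2$. The $j$-th term of $\sigma(\xi)$ is at least one when $\xi^2\geq\alpha_j\beta_j$, so $\sigma(\bar\xi)\geq m\geq3$.

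\medskip
\noindent{\bf Case (a).} By \eqref{two} we have $\theta(\bar\xi)\geq5\pi/4$, and \eqref{h1} holds with $\xi_0=\bar\xi$.

\medskip
\noindent{\bf Case (b).} Set
$$
\delta=\frac14\Big(1-\sin\frac{5\pi}{4m}\Big),\qquad N_m=\frac{4m}\delta,\qquad C_m=\frac{16m^4}{\delta^4}.
$$
If $a\leq\delta N$, then (a) holds. So let $\delta N<a<a_c$, and note that $p-1=2m/a\leq1/2$. We check \eqref{h2} with $\xi_0=\bar\xi$.

A maximum point $\xi_*$ of $\theta$ lies in $[\sqrt{\alpha_0\beta_0},\bar\xi\,]$, so $0\leq\log(\bar\xi/\xi_*)\leq2m/a=p-1$. The second derivative of $y\mapsto\arctan e^y$ is bounded by $1/4$, so that of $y\mapsto\theta(e^y)$ is bounded by $m/2$. Taylor's formula gives
\begin{equation}\label{tay}
\theta(\bar\xi)\geq\Theta(a)-\frac m4(p-1)^2 .
\end{equation}
Let $\xi_c$ be a maximum point in \eqref{theta} for the parameter $a_c$. Then $a_c\leq\xi_c\leq N$. All $2m$ terms in \eqref{theta}, taken with their signs, decrease with $a$. Keeping the increment of the first one only, we find
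$$
\Theta(a)-\pi\geq\arctan\frac{\xi_c}a-\arctan\frac{\xi_c}{a_c}\geq\frac{(a_c-a)\xi_c}{a_c^2+\xi_c^2}\geq\frac{a_c-a}{2N}.
$$
Since $a_c-a=aa_c(p-p_c)/(2m)$ and $a_c>a>\delta N$, this yields
$$
\Theta(a)-\pi\geq\frac{C_ma^2}{4mN^4}\geq\frac{4m^3}{a^2}=m(p-1)^2 .
$$
Together with \eqref{tay}, this proves \eqref{h2}.

\medskip
\noindent{\bf Case (c).} Here $a\leq1/4$, so $\alpha_j\leq2j+\frac14$ and $\beta_j\geq2j+\frac{19}4$. Take $\xi_0=\sqrt m$. Then
$$
\theta(\xi_0)=\sum_{j=0}^{m-1}\int_{\alpha_j}^{\beta_j}\frac{\xi_0\,dx}{x^2+\xi_0^2}\geq\frac92\sum_{j=0}^{m-1}\frac{\xi_0}{(2j+5)^2+\xi_0^2}\geq\frac94\int_5^{2m+5}\frac{\xi_0\,dx}{x^2+\xi_0^2},
$$
and the right-hand side tends to $9\pi/8$ as $m\to\infty$. Also,
$$
\sigma(\xi_0)\geq\tfrac12\,\#\{0\leq j<m:\ 2j+1\leq\sqrt m\}\to\infty .
$$
Both lower bounds are independent of $N$ and $p$. Hence $\sigma(\xi_0)\geq3$ and \eqref{h1} hold once $m$ exceeds an absolute constant. \qed

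\section{Proof of Theorem \ref{th4}}

By Proposition \ref{pred} we only have to exclude non-trivial bounded real solutions of \eqref{eq0}. Such solutions can be normalized by $\|u\|_\infty=1$ and $|u(0)|\geq1/2$, so by compactness it is enough to exclude them for $p=p_c$. Let $u$ be a bounded solution for $p=p_c$, and let $w$ and $E_k$ be as in Section 3.

Since $\Theta(a)=\pi$, all the polynomials $\xi\im P_\ell(i\xi)$ are non-negative on $\R$. If $\ell\geq1$, then $0<\theta_\ell<\pi$ on $(0,\infty)$ and $\theta_\ell'(0)>0$, so the only real zero is a double zero at the origin. Thus
$$
\xi\im P_\ell(i\xi)\geq c_\ell\, q_\ell(\xi)^2,\qquad c_\ell>0,
$$
where $q_\ell(\xi)=\xi$ for $\ell\geq1$, and $q_0$ is a non-zero real polynomial with only real zeros. From \eqref{Q} and Lemma \ref{lloc} we get, for every $Y$,
\begin{equation}\label{diss}
c_\ell\int_{-T+1}^T|q_\ell(-i\partial_t)w_Y|^2dt\leq C(E_T+E_{-T}).
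\end{equation}

\noindent{\bf Step 1:} Let $z$ be a real distributional solution of \eqref{eqw} which is bounded in $H^m(Z_k)\cap L^{p+1}(Z_k)$ uniformly in $k$. If $q_\ell(-i\partial_t)z_Y=0$ for all $Y$, then $z\equiv0$.

The assumptions imply $z=\Phi(\omega)+h(t)$, where $h$ is a finite sum of exponentials $e^{i\zeta t}$ with real $\zeta\neq0$ and constant coefficients. By \eqref{eqw}, the function $g(z)+P_0(\partial_t)h$ is independent of $t$ for a.e.\ $\omega$. Fix such an $\omega$ and put $y=\Phi(\omega)+h$. Then $G=g(y)$ equals a constant minus $P_0(\partial_t)h$, and $G'y=p\,y'G$.

Suppose $h\not\equiv0$, and let $\zeta>0$ be its largest frequency. As $P_0(i\zeta)\neq0$, this is also the largest frequency of $G$. Comparing the coefficients of $e^{2i\zeta t}$ in $G'y=p\,y'G$ gives $p=1$, which is false. Hence $h\equiv0$ and $\cL\Phi+g(\Phi)=0$. Testing with $\Phi$ and using $P_\ell(0)>0$, we obtain $\Phi\equiv0$.

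\medskip
\noindent{\bf Step 2:} We have $w\equiv0$.

By \eqref{Ek} and \eqref{diss}, $q_\ell(-i\partial_t)w_Y\in L^2(\R)$ for all $Y$. By \eqref{Ek} again, every sequence of translates $w(\cdot+k,\cdot)$ with $|k|\to\infty$ has a subsequence converging strongly in $L^2_{loc}\cap L^p_{loc}$. The limit satisfies the hypotheses of Step 1, so it is zero. Therefore $\|w\|_{L^2(Z_k)}\to0$ as $|k|\to\infty$.

We cover the annulus $e^{-k-1}\leq|x|\leq e^{-k}$ by a fixed number of small balls and use the first inequality in \eqref{int}. This gives
$$
E_k\leq C\sum_{|j-k|\leq1}\|w\|^2_{L^2(Z_j)}\to0\quad\mbox{ as }|k|\to\infty .
$$
Letting $T\to\infty$ in \eqref{diss}, we find $q_\ell(-i\partial_t)w_Y=0$ for all $Y$. Step 1 now applies to $w$ itself, and the proof is complete. \qed

\end{document}
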